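\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{ithm}{Theorem}[section]
\newtheorem{conj}[ithm]{Conjecture}
\newtheorem{lem}{Lemma}[subsection]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defn}[lem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\X}{\mathfrak X}\newcommand{\Y}{\mathfrak Y}
\newcommand{\J}{\mathcal J}\newcommand{\q}{\mathfrak q}
\newcommand{\fl}{\mathfrak l}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Arithmetic components of Bianchi eigenvarieties and self-duality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ash--Pollack--Stevens and Calegari--Mazur predict that a $p$-adic family with dense classical points is essentially self-dual. For $PGL_2$ over an imaginary quadratic field and any odd unramified $p$, split or inert, we prove this for every residually irreducible family of infinite degree over the weight space. At each level, at most finitely many residually irreducible families fail the prediction.
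\end{abstract}

\section{INTRODUCTION}

Let $F$ be an imaginary quadratic field and $G=\mathrm{Res}_{F/\Q}PGL_2$. Complex conjugation induces a Cartan-type involution $\iota$ of $G$. Fix a prime $p$ and a tame level, and let $\mathfrak E$ be the eigenvariety of $G$ built from overconvergent cohomology \cite{Han}. It lies over a two-dimensional weight space $\X$. Cuspidal classes occur only over the line $\X^\iota$ of parallel weights.

A component of $\mathfrak E$ of positive dimension is \emph{arithmetic} if its cuspidal classical points of algebraic weight are Zariski dense. It is then a curve over $\X^\iota$, of finite or infinite degree. We call it \emph{essentially self-dual} if its Galois representation satisfies $\rho^\iota\cong\rho\otimes\eta$ for a character $\eta$ with $\eta^2=1$. Twists of base change are the basic examples.

Xiang \cite{Xiang} constructs twisted eigenvarieties, which deform $\iota$-invariant eigensystems in families with dense classical points. That work is motivated by the converse, conjectured for $GL_3/\Q$ by Ash, Pollack and Stevens \cite{APS}. For our group the converse goes back to Calegari and Mazur \cite{CM}; see \cite{BSW} for finite slope.

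\begin{conj}\label{conj}
Every arithmetic component of $\mathfrak E$ is essentially self-dual.
\end{conj}

The evidence in \cite{APS,CM,Ser} consists of particular families shown not to be arithmetic, and of a conditional result at Artin points. Fu \cite{Fu} proved that there are $O(k)$ cusp forms of weight $k$. Base change already gives that many, so this bound does not separate the self-dual families from the others. In this paper we prove:

\begin{ithm}\label{main}
Let $p$ be odd and unramified in $F$. At any tame level, consider the arithmetic components that are residually absolutely irreducible and not essentially self-dual. Their union has finite degree over $\X^\iota$. In particular:
\begin{itemize}
\item[(a)] there are only finitely many of them;
\item[(b)] Conjecture \ref{conj} holds for every residually absolutely irreducible arithmetic component of infinite degree.
\end{itemize}
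\end{ithm}

On the Coleman--Mazur eigencurve the components of finite degree are exactly the ordinary ones \cite{HN}. We expect the same here, but do not prove it. The conjecture for components of finite degree, including Hida families, remains open. So does the conjecture for $GL_3$.

The proof compares a lower bound obtained at $p$ with an upper bound obtained at other primes.

\begin{ithm}\label{low}
Let $\Y$ be a union of arithmetic components as in \S2.2, of infinite degree. Let $\mathcal P$ be a residue class of admissible weights, with modulus prime to $p$. There are arbitrarily large $k\in\mathcal P$ for which $\Y$ has at least $k/(\log k)^{O(1)}$ small points of weight $k$.
\end{ithm}

Here ``small'' is a slope condition that implies classicality. For an unramified place $v$ of norm $\ell$, let $\tau_v(\pi)$ be $\tr^2/\det$ of the Satake parameter of $\pi$, and put $L_v=(\ell+1)^2-\ell\tau_v$. This is nonzero because $\pi_v$ is generic.

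\begin{ithm}\label{up}
Fix a level and a split prime $\ell=\fl\bar\fl\ge5$ not dividing it. For $k$ in a suitable residue class modulo a power of $\ell$, the set of forms of weight $k$ is the union of
\begin{itemize}
\item[(i)] a set of size $O(k\exp(-\sqrt{\log k}))$;
\item[(ii)] the set on which $(\tau_\fl-4)(\tau_{\bar\fl}-4)=0$;
\item[(iii)] boundedly many sets on each of which $L_\fl/L_{\bar\fl}$ is constant.
\end{itemize}
\end{ithm}

Both theorems use the exponent $a$ of the differential equation of a Galois representation on a fixed annulus. At a crystalline point of weight $k$, $2a$ is an integer of size $O(k)$.

At $p$, we show that many integer weights force a sheet of $\Y$ to join a second sheet with reflected exponent. This reflection is familiar from the ghost series \cite{BP,LTXZ}, but we use no form of the ghost conjecture. At $\ell$, the forms of weight $k$ give integer points $(2a,2a')$ on a curve. Either the curve is a line, which gives (iii), or it has few integer points.

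The main difficulty is that $a$ is not analytic near the crystalline points. In \S3 we construct analytic approximations to it at every scale, and show that they lose little information.

\section{PRELIMINARY}

\subsection{notation}
Analytic spaces are Berkovich spaces over $\mathbb C_p$, and $v=-\log_p|\cdot|$. Logarithms of norms are taken to base $p$. Implied constants may depend on the field, the level, the primes and fixed finite covers.

For odd $k\ge1$, a \emph{form of weight $k$} is a cuspidal representation $\pi$ of $G(\mathbb A)$ that is cohomological for $\mathrm{Sym}^{k-1}\otimes\overline{\mathrm{Sym}}{}^{k-1}$. We normalize its Galois representation to have cyclotomic determinant $\chi$ and Hodge--Tate weights $(1\pm k)/2$. It satisfies local-global compatibility up to semisimplification at every finite place, and it is crystalline above $p$ if $\pi$ is unramified there \cite{Var,AHTW}. At fixed level there are boundedly many dihedral forms of each weight, and each form has boundedly many twists.

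\subsection{arithmetic components}
Let $\Y$ be the normalization of a union of arithmetic components. We assume that they lie over one connected component of $\X^\iota$ and share one absolutely irreducible residual representation $\bar\rho$.

The weights $k$ in this component of $\X^\iota$ form a class modulo $2(p-1)$; call them \emph{admissible}. Fix a small closed disc $U$ around one of them, with coordinate $\kappa$ interpolating $k$. For $v\mid p$ let $u_v$ be the $U_v$-eigenvalue, and put
\[ s_v=v(u_v)/[F_v:\Q_p]\ge0,\qquad s=\textstyle\sum_v v(u_v). \]
We use the following standard facts \cite{Han,BSW}.

\begin{itemize}
\item[(E1)] The map $\Y\to\X^\iota$ is open, has discrete fibres and has no boundary. The sets $\{s\le h\}$ over $U$ are affinoid. There is an entire series $\sum c_nX^n$ with $|c_n|\le1$ whose Newton polygon at $\xi$ lists the numbers $s(y)$, $y\mapsto\xi$, each repeated according to the local degree $\deg y$. Its degree is the degree of $\Y$. For some $D$, it has $O(h^D)$ slopes $\le h$ when $h\ge1$.
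\item[(E2)] Call a point of admissible weight $k$ \emph{small} if all $s_v<(k-1)/2$. A small point comes from a form of weight $k$ unramified at $p$.
\item[(E3)] $\Y$ maps to the rigid deformation space of $\bar\rho$, and $\Y|_U$ maps into an affinoid $\mathcal Z$.
\end{itemize}

For the last assertion, one open subgroup of the Iwahori acts trivially modulo $p$ on the unit balls of all distribution modules with weight in $U$. By Hochschild--Serre, one power of the residual maximal ideal therefore kills their localized cohomology modulo $p$.

The next lemma uses the multiplicity one argument of \cite{BSW}.

\begin{lem}\label{etale}
At a small point $y$ we have $\deg y=1$, and distinct small points give distinct forms. If the form $\pi$ of $y$ satisfies $\pi^\iota\cong\pi\otimes\eta$, then the component through $y$ is essentially self-dual.
\end{lem}
\begin{proof}
Let $\pi_i$ be forms of bounded level with small refinements converging to $y$. Away from $p$, the inertial types of $\pi_i$ are eventually those of $\pi$. If infinitely many $\pi_{i,v}$ are special, then so is $\pi_v$, by genericity. So the conductor of $\pi_i$ eventually divides that of $\pi$.

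At this conductor, the generalized eigenspace of $y$ in cohomology is a line in degrees $1$ and $2$, and zero in other degrees. The localized complex is thus $\mathcal O\to\mathcal O$, where $\mathcal O$ is the local ring of $\X$. Hence there is at most one such eigensystem near $y$ in each weight. A form has at most one small refinement, so the first assertions follow.

If $\pi^\iota\cong\pi\otimes\eta$, then $\eta$ is unramified at $p$, and $\pi_i^\iota\otimes\eta$ also converges to $y$. So it equals $\pi_i$ for large $i$. Small points accumulate at $y$, which gives the last assertion.
\end{proof}

\subsection{differential equations}
Take an affinoid family of two-dimensional Galois representations, with determinant $\chi$, of an unramified extension of $\Q_p$ of degree $f\le2$. Its $(\varphi,\Gamma)$-module \cite{BC,KPX} is a sum of rank two modules $D_\sigma$ permuted by $\varphi$. Put $t=\log(1+T)$, and let $\nabla$ be the action of $\mathrm{Lie}\,\Gamma$.

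Write $x=\log|T|$. The function $t$ has $p^i(p-1)$ zeros on the circle $x_{i+1}=-1/p^i(p-1)$. Fix a large $i$. After passing to a finite cover of the base, choose bases on $x_{i-10}\le x\le x_{i+10}$.

For a section $e$ at a point of the base, $\log\|e\|_x$ is convex in $x$. We call its derivatives the \emph{windings} of $e$. We have
\begin{equation}\label{phi}
\log\|\varphi e\|_{x/p}=\log\|e\|_x+O(1).
\end{equation}
So if $\varphi^fe=ue$, the windings of $e$ on $[x_{i-7},x_{i+7}]$ lie between $-O(1)$ and $O(v(u)+1)$.

Fix a thin closed annulus $I$ around $x_*=1.01\,x_{i+1}$. On $I$, the operator $\nabla/t$ is a connection $E_\sigma$ with trivial determinant. We write it as $\theta+M$, where $\theta=T\,d/dT$ and $\tr M=0$. Suppose that $\nabla e=\frac{1+\kappa}2e$ with $\kappa$ near $\Z_p$. After dividing $e$ by a unit of norm one we get
\begin{equation}\label{lam}
(\theta+M)e=\lambda e,\qquad \lambda=p^i(1+\kappa)/2.
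\end{equation}

At a crystalline point of weight $k$, the connection is trivial. The solutions of $\nabla e=\frac{1+k}2e$ are then the elements of $t^{(1+k)/2}D_{\rm cris}$. The Hodge line gives a nonzero solution in each $D_\sigma$ that vanishes to order $k$ at all zeros of $t$ on the circle $x_{i+1}$.

Locally on $\Y$, global triangulation \cite[\S6.3]{KPX} gives sections $e_\sigma$, nonzero at every point, with $\nabla e_\sigma=\frac{1+\kappa}2e_\sigma$. Their lines are permuted by $\varphi$, and $\varphi^f$ acts by an eigenvalue of valuation $v(u_v)$. Here $\sigma$ runs over the two embeddings of $F$.

\section{EXPONENTS IN FAMILIES}

In this section $p$ is any odd prime. We rescale $T$ so that $I$ is centred at $x=0$. Fix a large power $q$ of $p$. All widths $w$ below are large in terms of $q$.

\subsection{models}

\begin{defn}
A model of $\theta+M$ over an affinoid, of width $w$ and period $Q\le w^2$ (a power of $p$), is a change of basis $S$ with the following properties. It has determinant one, and may involve an overall factor $T^{1/2}$. It has norm at most $p^{10w}$ on $|x|\le w/Q$. It transforms $\theta+M$ into
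\[ \theta+Q\sum_nN_nT^{Qn},\qquad |N_n|\le p^{\,b-w|n|},\quad b=w^{1/10}. \]
We put $g=-Q^2\det N_0$, and write $X\approx Y$ if $|X-Y|\le p^{-w/3}$.
\end{defn}

An exponent $m$ is a \emph{dominant mode} of a Laurent series at $x$ if the term $T^m$ has maximal norm there. A connection is \emph{Robba} if its generic radius of convergence is maximal on $I$.

The averaging in (d) below is due to Dwork and Christol--Mebkhout; see \cite[Chapter 13]{Ked}. The refinement (c) imitates the KAM treatment of resonances \cite{El}.

\begin{lem}\label{model}
In (a)--(c), suppose that a model is given.
\begin{itemize}
\item[(a)] Let $e\ne0$ solve $(\theta+M)e=\lambda e$ at a point, with $|\lambda|\le1$. Every dominant mode $m\in\frac12\Z$ of $S^{-1}e$ on $|x|\le w/2Q$ satisfies $(m-\lambda)^2\approx g$. If $m$ is dominant at $x=0$, then the mean winding of $e$ is at most $m+20Q$ on $[-w/Q,0]$, and at least $m-20Q$ on $[0,w/Q]$.
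\item[(b)] Where $\dist(\sqrt g,\Z_p)>p^{-w/100}$, a change of basis $\approx1$ on $|x|\le w/4Q$ gives the constant form $\theta+QN_\infty$, with $N_\infty\approx N_0$ and $-Q^2\det N_\infty\approx g$.
\item[(c)] For $0\le n<qQ/2$, the \emph{cell} on which $2\sqrt g\equiv\pm n\pmod{qQ}$ has a model of period $qQ$ and width $qw/4$. Its function $g$ is $\approx(\sqrt g-n/2)^2$, for the root $\sqrt g\equiv n/2$.
\item[(d)] A point at which the connection is Robba has a neighbourhood with a model of arbitrarily large width.
\end{itemize}
\end{lem}
\begin{proof}
On $|x|\le w/2Q$, the nonconstant part $R$ of the connection matrix has norm at most $p^{b-w/2}$. The coefficient of $T^m$ in the equation then gives the first part of (a). Convexity and the bound on $S$ give the second.

The other parts use one elimination step. Let $\mathrm{pr}$ be a projector commuting with $L=\theta+Q\ad N_0$, such that $\mathrm{pr}$ and $L^{-1}\mathrm{pr}$ have norm at most $p^{w/20}$. The contraction principle solves
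\[ LX=-\mathrm{pr}(R+RX-XR'),\qquad R'=(1-\mathrm{pr})(R+RX-XR'). \]
The change of basis $1+X$ replaces $R$ by $R'$. We divide it by $\sqrt{\det(1+X)}$ to keep the trace zero.

For (b), eliminate the part lying in the image of $\ad N_0$. What remains commutes with $N_0$. Its nonconstant part is removed by the exponential of a primitive on $|x|\le w/4Q$.

For (c) with $n=0$, eliminate the modes not divisible by $qQ$. If $n\ne0$, let $P$ be the eigenprojector of $QN_0$ for $\sqrt g$; it has norm at most $p^{2b}$. On the four blocks of mode $Qm$, the operator $L$ acts by $Qm$ or $Qm\pm2\sqrt g$. Eliminate the blocks for which $Qm$, respectively $Qm\pm n$, is not divisible by $qQ$. Then apply $T^{-n/2}P+T^{n/2}(1-P)$.

A new mode $qQm'\ne0$ comes from an old mode $Qm$ with $|m|\ge q|m'|/2$. So the new coefficients are bounded by $p^{Cb-qw|m'|/4}$, with $C$ absolute. For large $q$ this is a model.

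For (d), work first at the point. The group $\mu_Q$ acts semilinearly by Taylor series, with norm $O(Q)$ by the Dwork--Robba bound \cite{DR}. Decompose the basis vectors $e_1,e_2$ into eigenvectors $e_{j,A}$, $A\in\Z/Q$. Then $\sum_A\det(e_{1,A},e_{2,-A})=1$, so some summand has constant term of absolute value at least $1$. This summand is a series in $T^Q$ of norm $Q^{O(1)}$. For large $Q$, it is therefore a constant times a unit close to $1$ on a fixed smaller annulus.

Normalize this pair of vectors and multiply them by $T^{\mp n/2}$, where $n\equiv2A\pmod Q$ and $|n|<Q/2$. This gives a model with $w\asymp Q$. Case (b) would contradict the Robba condition. So we may refine once and assume $|g|\le|Q|^2$. Finally, approximate $S$ by a change of basis defined near the point, and eliminate the small resulting modes that are not divisible by $Q$.
\end{proof}

\subsection{the resonant set}
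Start from a model. At each point, either (b) applies, or the point is interior to a cell and we refine. Let $\J$ be the closed set of points where this process never stops. We call them \emph{resonant}. By (a), a point with a nonzero horizontal section is resonant.

Off $\J$, the connection locally has a constant form, with eigenvalues $\pm a\notin\Z_p$. The \emph{exponent} $a$ is analytic, and is well defined up to sign and $\frac12\Z$. Put $\Delta=-\log\dist(a,\Z_p)$, with $\Delta=\infty$ on $\J$. By (a) and (b), in every model
\[ \min(\Delta,w/100)=\min(-\log\dist(\sqrt g,\Z_p),\,w/100). \]
The cells are disjoint. So a connected set on which $\Delta\ge R$, with $R$ large, lies in one model of period $Q\asymp p^R$.

\begin{lem}\label{flat}
Let $C$ be a smooth connected curve with a model, and assume $C\not\subset\J$. Then $\J$ consists of points of type $1$. Let $\xi_r$ be the Gauss point of radius $p^{-r}$ around $y\in\J$. Then for large $r$,
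\[ r\ll\Delta(\xi_r)\ll r(\log r)^2. \]
The constants are locally uniform in $y$ and in families of connections.
\end{lem}
\begin{proof}
Follow a segment from a nonresonant point to the first resonant point $y$ on it, and parametrize it by length $r$. Its final part is the skeleton of an annulus or a path into a disc. So $v(f)$ is concave along it for every analytic $f$.

Let $r(R)$ be the last time at which $\Delta\le R$. Take $R_0$ large, and put $R_{j+1}=R_j^2$ and $r_j=r(R_j)$. After time $r_j$ the segment lies in one model with $w>100R_{j+2}$. By the maximum principle, so does the corresponding annulus or disc.

Choose $\alpha\in\Z_p$ with $|\sqrt{g(y)}-\alpha|\le p^{-w/100}$. The function $\phi=v(g-\alpha^2)$ is concave and nonnegative. By connectedness, $R\le\phi(r(R))\le2R$ for $R_j\le R\le R_{j+2}$. Put $\sigma_j=(r_{j+1}-r_j)/R_{j+1}$. Concavity gives
\[ r(R)-r_j\ge\sigma_jR/2\qquad(R_{j+1}\le R\le R_{j+2}). \]
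Hence $\sigma_{j+1}\ge\sigma_j/4$, and $r(R)\gg R/(\log R)^2$. So the segment has infinite length, and $y$ has type $1$.

Now $\Delta(\xi_r)$ is nondecreasing by the maximum principle, which gives the upper bound. The function $g-\alpha^2$ has a zero in each disc considered, so $\phi$ has derivative at least $1$. This gives the lower bound. Only $R_0$, $r_0$ and $\sigma_0$ enter the constants, and they are locally controlled by the continuity of $\Delta$.
\end{proof}

Suppose that a refined model with $w>100\Delta(\xi_r)$ is defined on the disc of radius $p^{1-r}$ around $y$. There $|g|\le1$. So for every constant $c$,
\begin{equation}\label{zeros}
v_{\xi_r}(g-c)\le2\Delta(\xi_r),\quad\text{and $g-c$ has at most $2\Delta(\xi_r)$ zeros within $p^{-r}$ of $y$.}
\end{equation}

\subsection{a lower bound for the Wronskian}
Take two connections with models on a disc, neither of them resonant everywhere. Let $\partial$ be the coordinate derivation of the disc. The complement of $\J\cup\J'$ is connected. On it we have the single-valued analytic functions
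\[ \q=(\partial a)^2,\qquad \q'=(\partial a')^2,\qquad W=\q\,\partial\q'-\q'\,\partial\q. \]

\begin{lem}\label{wron}
If $W\ne0$ and $y\in\J\cap\J'$, then $v_{\xi_r}(W)\le Cr^2$ for large $r$. The constants are locally uniform as before.
\end{lem}
\begin{proof}
We approximate $\q$ by meromorphic functions, using a Pfaffian version of Hill's determinant. In a model put $z=T^Q$, $N=\sum N_nz^n$ and $\mathcal L=z\partial_z+\ad N$. For $\mathfrak{sl}_2$-valued Laurent series, let $\langle u,u'\rangle$ be the constant term of $\tr(uu')$. The form $B(u,u')=\langle\mathcal Lu,u'\rangle$ is alternating.

Let $J+1$ be a power of $p$, and let $V_J$ be the span of the modes $|n|\le J$. It has odd dimension. The principal sub-Pfaffians of $B|_{V_J}$ form a vector $\psi\in V_J$ with $B(\psi,V_J)=0$.

The construction is equivariant under $z\mapsto cz$. So $\psi_n$ is an integral polynomial of degree at most $3J+1$ in the entries of the $N_m$, of total weight $n$ when $N_m$ has weight $m$. Hence
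\[ |\psi_n|\le p^{(3J+1)b-w|n|}. \]
Also, $\mathcal L\psi$ has only modes $|n|>J$.

Work at a point $\xi_r$ where $\Lambda=b+\Delta+r$ is $o(w)$. Let $G$ be the change of basis in Lemma \ref{model}(b). In the constant form, the kernel of $\mathcal L$ is spanned by $N_\infty$. Inverting $\mathcal L$ on the complement gives
\[ G^{-1}\psi G=\gamma N_\infty+O(\epsilon),\qquad \epsilon=p^{O(J\Lambda)-wJ/2}. \]

We claim that $|\gamma|=p^{O(J\Lambda)}$. The space $G^{-1}V_JG$ projects isometrically onto $V_J$. It is the graph of a map with entries at most $p^{-w|n-n'|/4}$. Thus $B|_{V_J}$ becomes the constant form plus an error with entries at most $p^{b-w(d_n+d_{n'})/4}$, where $d_n=J+1-|n|$.

On the complement of $N_\infty$, the constant form has determinant of absolute value $p^{O(J\Lambda)}$. Its inverse in mode $n$ has norm at most $p^{O(\Lambda)}d_n$, since $|n|_p=|d_n|_p$ for $n\ne0$. So the error does not change the absolute value of this determinant. This proves the claim.

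Put $h=\langle\psi,\psi\rangle$ and $\omega=\langle\psi,\partial N\rangle$. The difference $\partial N-G(\partial N_\infty)G^{-1}$ lies in the image of $\mathcal L$, so it is orthogonal to $GN_\infty G^{-1}$. Therefore
\[ |h|=p^{O(J\Lambda)},\qquad \q=Q^2\omega^2/2h+O(\epsilon). \]
Do the same for the second connection, and clear denominators. We get a function $\Phi$ that is analytic wherever both models are defined, with $\Phi=(hh')^2W+O(\epsilon)$ at $\xi_r$.

Put $V(r)=\max(1,v_{\xi_r}W)$. Given a large $r'$, take $r=C\log r'$ such that the disc of radius $p^{1-r}$ lies in models of width $\asymp r'^2$. This is possible by Lemma \ref{flat}. Take $J\asymp V(r)$. Then $\Lambda\ll r'^{1/5}$ at $\xi_r$, and $\Lambda\ll r'^{6/5}$ at $\xi_{r'}$.

Both $v_{\xi_r}\Phi$ and $-v_{\xi_{r-1}}\Phi$ are at most $O(Jr'^{1/5})$. By concavity, $v_{\xi_{r'}}\Phi\le O(Jr'^{6/5})$. This is $o(wJ)$, so the error $\epsilon$ is harmless, and
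\[ V(r')\ll r'^{6/5}\,V(C\log r'). \]
The lemma follows by induction on $r'$, starting from a compact range on which $V$ is bounded.
\end{proof}

\section{GROWTH OF ARITHMETIC COMPONENTS}

In this section we prove Theorem \ref{low}.

\subsection{labels}
By \eqref{lam}, the generic radius of convergence of $E_\sigma$ tends to its maximum as $\dist(\kappa,\Z_p)\to0$. By the Dwork--Robba bound, all limits in $\mathcal Z$ of such points are Robba. Cover this compact limit set by the interiors of finitely many \emph{charts}, meaning affinoids with a model for each $\sigma$.

By compactness, there are finitely many functions $\phi_j=\log\max(|f_j|,\delta)\le0$, with $f_j\in\mathcal O(\mathcal Z)$, and a number $\delta'>0$, with the following property. A subset of $\Y|_U$ with weights near $\Z_p$ maps into one chart if every $\phi_j$ oscillates on it by at most $\delta'$.

Let $H$ be large, and write $X\preccurlyeq Y$ for $X\le Y(\log H)^{O(1)}$. All slopes and integer weights below are at most $H^A$, where $A=D+4$. Let $U_1\subset U$ be a disc of radius $p^{-R}$ centred at an integer, where $(\log H)^{10}\le p^R\le H$. Let $\xi_1$ be its Gauss point. For an integer $k\in U_1$, let $B_k$ be a closed disc of radius $\asymp H^{-3A}$ around $k$, with Gauss point $\zeta_k$.

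Take a connected set over $U_1$ that maps into one chart. By \eqref{lam} and Lemma \ref{model}(a), it lies in one refined model for each $\sigma$, with $w\asymp(\log H)^2$ and $Q\preccurlyeq1$. Let $m_\sigma$ be a dominant mode of $S^{-1}e_\sigma$ at the centre of $I$. We call $n_\sigma=m_\sigma/p^i$ the \emph{labels}, and put $n=\max n_\sigma$. Then
\begin{equation}\label{lab}
-O(Q)\le n_\sigma\le O(s+Q),\qquad s_v\le1.03\,n+O(Q).
\end{equation}
The first bound comes from \S2.3. For the second, use \eqref{phi} on $[px,x]$, where $x$ is the left end of $I$. This interval has length at most $1.03\,p^{-i}$, and the windings of $e_\sigma$ on it are at most $m_\sigma+O(Q)$.

The relation $(m_\sigma-\lambda)^2\approx g$ has three consequences.
\begin{itemize}
\item[(L1)] Two modes $m\ne m'$ can both be dominant only if $|2\lambda-m-m'|\le p^{-w/4}$. Elsewhere the labels are unique and locally constant. This holds in particular over the segment $[\xi_1,\zeta_k]$.
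\item[(L2)] Over $B_k$, the integer $(2m_\sigma-p^i(1+k))^2$ is locally constant. So on a connected set, $n_\sigma$ can change only to $k+1-n_\sigma$.
\item[(L3)] Over $[\xi_1,\zeta_k]$, one mode is dominant on all of $|x-x_*|\le w/2Q$. So the labels in two charts differ by $\preccurlyeq1$.
\end{itemize}

\subsection{staying in one chart}
Let $\xi_0$ be the Gauss point of $U$, and put
\[ \Theta(h)=\sum_{y\mapsto\xi_0}\deg(y)\,p^{-s(y)/h}. \]
Let $\psi$ be $-s/h$ or $\phi_j-s/h$. It is subharmonic. So $p^\psi$ is subharmonic, and its Laplacian dominates a multiple of $p^\psi|d\psi|^2$. Here $d$ is the derivative along edges for the canonical metric of $\Y$.

The trace of $p^\psi$ to $U$ is positive, subharmonic and at most $\Theta(h)$. By Jensen's formula, its Laplacian has mass $O(\Theta(h))$ on a fixed smaller disc. That disc contains $\asymp p^R$ disjoint choices of $U_1$.

Fix a large constant $C_0$, and let $\Omega$ be the part of $\{s\le C_0h\}$ over $U_1$. We can thus choose $U_1$ so that for all powers of two $h\le H^2$,
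\[ \mathcal E:=\int_\Omega\Big(|ds/h|^2+\sum_j|d\phi_j|^2\Big)\preccurlyeq\Theta(h)p^{-R}. \]
Every fibre of $\Omega$ has total degree $O(\Theta(h))$. We use these bounds in two ways.

First, the derivatives $d\phi_j$ are integers, so the total variation of $\phi_j$ on $\Omega$ is at most $\mathcal E$. Remove the points where $\phi_j\in c_j+\delta'\Z$, for suitable generic $c_j$. This removes $O(\mathcal E)$ points, all of type $3$, which we call \emph{cuts}. Each remaining connected piece maps into one chart.

Second, suppose that the points over $\xi_1$ with $h\le s\le2h$ have total degree $\mathcal A>0$. Choose one of them at random, and lift $[\xi_1,\zeta_k]$ from it at random, making every choice in proportion to the local degree. Stop the lift if it leaves $\Omega$. An edge of degree $d$ is used with probability at most $d/\mathcal A$, and its image in $U$ is $d$ times as long as the edge. By Cauchy--Schwarz, the expected variation of $s/h$ and of the $\phi_j$ along the lift is
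\begin{equation}\label{var}
O\big(\mathcal A^{-1}(\mathcal E\,\Theta(h)\log H)^{1/2}\big).
\end{equation}
Call a lift \emph{good} if it stays in one chart and in $\{s\le3h\}$.

\subsection{reflection of labels}

\begin{prop}\label{reflect}
Let $\Lambda\ge1$ and $p^R\asymp\Lambda^2(\log H)^{C_1}$, with $C_1$ a large constant. Choose $U_1$ as above. Assume that $\mathcal A\ge\Theta(h)/\Lambda$, that $\Theta(h)\le H^{D+1}$, and that $h\ge H^c$ for a fixed $c>0$. Then:
\begin{itemize}
\item[(a)] $h\preccurlyeq\Lambda^2\Theta(h)$;
\item[(b)] for some $k\in\mathcal P$ with $h\le k\preccurlyeq\Lambda^2\Theta(h)$, there are at least $\mathcal A/2$ small points of weight $k$.
\end{itemize}
\end{prop}
\begin{proof}
By \eqref{var}, for each $k$ the lift is good with probability $1-o(1)$.

(a) We may assume that $h/\Lambda^2\Theta(h)$ exceeds a large power of $\log H$. An interval of length $\asymp h$ then contains $\asymp hp^{-R}$ admissible $k\in U_1$. For most of them there is no cut over $B_k$.

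By averaging, some starting point $y_1$ has a good lift for most admissible $k\in U_1$ of size $O(h)$. Let $n_\sigma$ and $n\asymp h$ be its labels. Take such a $k$ in $[2.2n,2.8n]$, with no cut over $B_k$. We suppress errors $\preccurlyeq1$ in the labels.

Let $Y$ be the component of $\Omega|_{B_k}$ containing the end of the lift. By (L2), its labels are $n_\sigma$ or $k-n_\sigma$. By \eqref{lab} we have $s<C_0h$ on $Y$. So $Y$ is a whole component of $\Y|_{B_k}$, and it is finite over $B_k$.

We claim that some point of $Y$ over $\zeta_k$ has a reflected label $k-n_\sigma$. Suppose not. Then $s_v\le1.04n$ on the Shilov boundary of $Y$, and hence on $Y$. A point of $Y$ of weight $k$ is therefore small, and so it is crystalline.

At this point let $e\in D_\sigma$ be the solution from \S2.3 that vanishes to order $k$ on the circle $x_{i+1}$. Choose $\sigma$ so that $\varphi^{-1}e\in D_{\sigma'}$ with $n_{\sigma'}=n$.

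The windings of $e$ near $x_{i+1}$ are $O(k)$. Indeed, $e$ is a sum of $\varphi^f$-eigenvectors of slopes $s_v$ and $k-s_v$. By \eqref{phi}, their norms cannot agree at both $x_*$ and $x_*/p^f$. So the convex function $\log\|e\|_x$ lies below an $O(k)$-Lipschitz function and touches it at an interior point. The same argument applies to $\varphi^{-1}e$.

By Lemma \ref{model}(a), the dominant modes of $e$ are therefore $p^in_\sigma$ or $p^i(k-n_\sigma)$. Those of $\varphi^{-1}e$ are $p^in$ or $p^i(k-n)$. Hence the winding of $e$ is at least $0$ just before $x_{i+1}$. By \eqref{phi} it is at most $p^{i+1}(k-n)$ just after. It jumps there by at least $kp^i(p-1)$. This gives $pn\le k$, which is false since $p\ge3$. The claim follows.

From a point with a reflected label, lift the segment back from $\zeta_k$ towards $\xi_1$. Stop at the first cut, or over $\xi_1$. By (L1) the labels are constant along the way, so the path stays in $\Omega$.

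There are $O(\mathcal E+\Theta(h))\preccurlyeq\Theta(h)$ possible ends. Each end determines $k-n_\sigma$ for some $\sigma$, and so accounts for $\preccurlyeq1$ values of $k$. Thus $hp^{-R}\preccurlyeq\Theta(h)$.

(b) Put $K=(h+\Theta(h)+p^R)(\log H)^{C}$ with $C$ large. By (a), $K\preccurlyeq\Lambda^2\Theta(h)$. Some $k\in\mathcal P\cap U_1\cap[K,2K]$ has no cut over $B_k$.

The labels on $\Omega$ are $O(h)$, and $k$ is much larger than $h$. So by (L1) the labels are locally constant over $B_k$. The components reached by good lifts are therefore finite over $B_k$, with $s=O(h)$. Their total degree is at least $\mathcal A/2$. Their points of weight $k$ are small, and have degree one by Lemma \ref{etale}.
\end{proof}

\subsection{proof of Theorem \ref{low}}
Let $s(1)\le s(2)\le\cdots$ be the slopes at $\xi_0$. By (E1), $s(m)\gg m^{1/D}$ for large $m$. Given a large $m_0$, choose $m\ge m_0$ that maximizes $m/s(m)^{D+1}$, and put $H=s(m)$. Then
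\[ \Theta(h)\ll m\max(1,h/H)^{D+1}. \]

The $c_j$ are bounded by $1$ on a disc larger than $U$. So $v_{\xi_0}(c_j)\le v_{\xi_1}(c_j)\ll R\,v_{\xi_0}(c_j)$, and the same inequalities hold for the sums of the first $j$ slopes.

Suppose first that $m\le H^{1/(3D+8)}$. The $m$-th slope at $\xi_1$ lies between $H/m$ and $O(RmH)$. Apply Proposition \ref{reflect}(a) at this slope, with $\Lambda=(m\log H)^{D+2}$. We get $H/m\preccurlyeq m^{3D+6}$, a contradiction. Hence $m>H^{1/(3D+8)}$.

Now take $\Lambda=(\log H)^2$, so that $R\ll\log\log H$. The slopes at $\xi_1$ of index between $m/4$ and $m/2$ are $\gg m^{1/D}$ and $\ll RH$. Some dyadic interval $[h,2h]$ contains $\gg m/\log H$ of them. For this $h$ we have $\Theta(h)\ll mR^{D+1}$, so Proposition \ref{reflect}(b) applies. It gives $k\in\mathcal P$ with $\log k\asymp\log H$ and $k\preccurlyeq\mathcal A$, and at least $\mathcal A/2$ small points of weight $k$. \qed

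\section{CLASSICAL POINTS AT AN AUXILIARY PRIME}

In this section we prove Theorem \ref{up}. We apply \S2.3 and \S3 with $\ell$ in place of $p$.

\subsection{a surface containing the classical points}
Let $\Pi$ be the $\ell$-adic completed $H^1$ at the given level. It is an admissible unitary representation of $PGL_2(\Q_\ell)^2$. We use the following consequences of Pa\v sk\=unas' theory \cite{Pas}; see \cite[\S3]{Pan} for products of groups.

\begin{itemize}
\item The two local pseudodeformation rings act on $\Pi$. Together with the Hecke operators, they generate an algebra $\mathbb T$ that is finite over their completed tensor product.
\item A closed point $y$ of $\mathbb T[1/\ell]$ gives two local Galois representations $V,V'$. The space $\Pi[y]$ contains $\Pi_1\widehat\otimes\Pi_2$, where $\Pi_1,\Pi_2$ are irreducible constituents of the Banach representations attached to $V,V'$. Their infinitesimal characters are given by the Sen weights \cite{Dos}.
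\item Forms of weight $k$ give distinct points. There $V,V'$ are, up to semisimplification, crystalline of weights $(1\pm k)/2$, with Frobenius given by the Satake parameters at $\fl,\bar\fl$.
\end{itemize}
These points lie in one affinoid, by the argument for (E3).

The next lemma follows the method of \cite{AW13,AW14,Fu}.

\begin{lem}\label{gk}
Let $\Pi'$ be an admissible Banach representation of an open compact subgroup of $PGL_2(\Q_\ell)^d$, with torsion dual and a commuting action of $\mathbb T$. Let $\lambda$ be an integral infinitesimal character, and let $C$ be an irreducible affinoid in the rigid space of $\mathbb T$. Suppose that for each closed point $y\in C$, the space $\Pi'[y]$ contains a completed tensor product of $d$ infinite-dimensional representations, with infinitesimal character $\lambda$. Then $\dim C\le d-1$.
\end{lem}
\begin{proof}
Extend scalars of the dual of $\Pi'$ to the $n$-th affinoid enveloping algebra, and let $M_n$ be the largest quotient with character $\lambda$. The corresponding quotient algebra is a domain of dimension $2d$. The Iwasawa algebra of a congruence subgroup embeds in it \cite{AW14}. So $\dim M_n\le2d-1$.

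Take $f\in\mathbb T$ nonconstant on $C$. The modules $M_n$ are noetherian. So for all but countably many $c\in\overline\Q_\ell$, the operator $f-c$ is injective on every $M_n$, and taking its cokernel lowers the dimension. Choose such a $c$ in $f(C)$, pass to a component of $C\cap\{f=c\}$, and repeat.

After $\dim C$ steps we reach a point $y$. The remaining modules surject onto those attached to the tensor product in $\Pi'[y]$. For large $n$ these have dimension at least $d$ \cite[\S10]{AW13}. Thus $d+\dim C\le2d-1$.
\end{proof}

\begin{prop}\label{surface}
For all but finitely many odd $k$, the locus where $V$ and $V'$ both have Sen weights $(1\pm k)/2$ has dimension at most one. It contains no curve along which $V$, or $V'$, is crystalline or reducible.
\end{prop}
\begin{proof}
In unequal weights there is no cuspidal cohomology, and the boundary cohomology has bounded dimension. An Iwasawa module of positive rank has multiplicities proportional to the dimension of the coefficients \cite{Fu}. Hence $\Pi$ has torsion dual. So does $\Pi_k=\mathrm{Hom}_K(\mathrm{Sym}^{k-1},\Pi)$, for $K$ open compact in the first factor.

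For $k\ge3$, the representations $\Pi_1,\Pi_2$ are infinite-dimensional. Lemma \ref{gk} applied to $\Pi$ gives the first assertion. If $V$ is irreducible and crystalline, then $\Pi_1$ contains $\mathrm{Sym}^{k-1}$ as a representation of $K$. So Lemma \ref{gk} applied to $\Pi_k$ excludes a curve of such points.

If $V$ is reducible, then $\Pi_1$ is a continuous principal series. Along a connected curve of fixed weight, its inducing character has at most two possible restrictions to $\Z_\ell^\times$. Consider the ordinary part of $\Pi$ for the first factor. Its eigenspaces at tame twists of dominant algebraic characters embed in spaces $\Pi_k$. So its dual is torsion, and remains torsion at all but finitely many characters of $\Z_\ell^\times$. Apply Lemma \ref{gk} to the sum of the two relevant eigenspaces.
\end{proof}

Discard finitely many weights, and boundedly many forms in each weight. The remaining forms lie on affinoid surfaces, and have $V,V'$ irreducible. After passing to a finite normal cover and removing finitely many weights, we may assume that $V,V'$ are families of representations and that the weight $\kappa$ is a smooth function.

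The closure of the crystalline points is compact and consists of Robba points. By Lemma \ref{model}(d), it is covered by finitely many affinoids carrying models for both connections.

Now restrict to a small disc $U$ of weights around an integer. By Kiehl's tubular neighbourhood theorem \cite{Kie}, we reduce to finitely many products $C\times U$, with $C$ a smooth connected affinoid curve. Call a point \emph{regular} if it comes from a remaining form with $\tau_\fl\ne4$ and $\tau_{\bar\fl}\ne4$.

\subsection{the exponent near a crystalline point}
Fix a regular point of weight $k$. Let $z$ be a local coordinate on $C$ centred at it. Put $\vartheta=(\kappa-k)/2$, $\mathfrak m=(\vartheta,z)$ and $L=L_\fl$.

\begin{lem}\label{germ}
There is a power series $\nu\in\mathfrak m$, with $\nu(0,z)\ne0$, having the following property. Modulo every power of $\mathfrak m$, the connection of $V$ has a constant form $\theta+N$, with
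\[ -\det N\equiv\gamma\,(c\nu^2+\vartheta^2/L)\pmod{\mathfrak m(\vartheta,\nu)^2}. \]
Here $\gamma=\ell^{2i}(\ell-1)^2$ and $c=(\ell-1)^{-2}-L^{-1}\ne0$.
\end{lem}
\begin{proof}
Work modulo a power of $\mathfrak m$. The connection is then unipotent, so it has a constant form.

Twist the $(\varphi,\Gamma)$-module by a power of $t$, and enlarge it $k$ times along the Sen eigenline of larger weight. This does not change it on $I$. The result $\mathcal N$ has Sen weights $\pm\vartheta$, and modulo $\mathfrak m$ it is generated by $D_{\rm cris}$.

Its Sen operator $\Sigma$ on the circle $x_{i+1}$ preserves the image of the penultimate lattice. This image is a line lifting a Frobenius translate of the Hodge line. That translate is not $\varphi$-stable, since $V$ is irreducible. The two Frobenius eigenvalues have ratio $r\ne1$, since $\tau_\fl\ne4$. So we can choose a basis lifting an eigenbasis in which the line is spanned by $(1,1)$. Up to the sign of $\vartheta$,
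\[ \Sigma=\begin{pmatrix}\nu&\vartheta-\nu\\ \vartheta+\nu&-\nu\end{pmatrix}. \]

Put $\mathfrak a=(\vartheta,\nu)$. Modulo $\mathfrak a$, the operator $\nabla/t$ preserves $\mathcal N$ and is unipotent. Its monodromy vanishes because $L\ne0$. So $V$ is crystalline modulo $\mathfrak a$. The crystalline locus is a closed analytic subspace \cite{BC}. Hence $\nu(0,z)\ne0$ by Proposition \ref{surface}.

Lift a horizontal basis modulo $\mathfrak a$ to a basis modulo $\mathfrak{ma}$. The connection form then has simple poles, with residue $\Sigma$ at each zero of $t$ on the circle $x_{i+1}$. Its residue on $I$ is $N$. By compatibility with Frobenius, its residue just beyond the circle is $\ell\,\mathrm{Ad}(\varphi)N$. The residue theorem gives
\[ (\ell\,\mathrm{Ad}(\varphi)-1)N\equiv\ell^i(\ell-1)\Sigma\pmod{\mathfrak{ma}}. \]
The operator on the left has eigenvalues $\ell-1$, $\ell r-1$ and $\ell/r-1$. The last two have product $L$, which gives the formula. Finally $c\ne0$ because $\tau_\fl\ne4$.
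\end{proof}

\begin{cor}\label{ratio}
The fibre $C\times\{k\}$ is contained in neither $\J$ nor $\J'$. Suppose that $\q'=\alpha(\kappa)\q$ at all nearby nonresonant points, where $\partial=\partial/\partial z$ and $\alpha$ is analytic and nonzero at $k$. Then $L_\fl/L_{\bar\fl}=\alpha(k)$.
\end{cor}
\begin{proof}
Consider the Gauss point of radius $\varrho\to0$ in the fibre, or of radii $(\varrho^m,\varrho)$ in the coordinates $(\vartheta,z)$. There the connection differs from a truncation of $\theta+N$ by an arbitrarily high power of $\varrho$. On the other hand $|\det N|$ is at least a fixed power of $\varrho$. The elimination of Lemma \ref{model}(b) therefore applies. It gives an exponent $a\notin\Z_\ell$, with $a^2=-\det N$ to high order. This proves the first assertion.

Let $m$ be the smaller of the orders of $\nu(0,z)$ and $\nu'(0,z)$. The leading form of $a^2/\gamma$ is $\mathcal Q=c(uz^m+\beta\vartheta)^2+\vartheta^2/L$, and similarly for $a'$.

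If $u=0$, then $|\q|=o(\varrho^{2m-2})$. If $u\ne0$, the leading term of $\q$ is
\[ \gamma\,(mz^{m-1})^2\,cu^2\,\big(1-\vartheta^2/(L\mathcal Q)\big). \]
One of $u,u'$ is nonzero, so the hypothesis forces both to be nonzero. Comparing leading terms gives $c'u'^2=\alpha(k)cu^2$, and then $L\mathcal Q=L'\mathcal Q'$. The coefficient of $z^{2m}$ in the last equation gives $L=\alpha(k)L'$.
\end{proof}

\subsection{proof of Theorem \ref{up}}
Below we shrink $U$ finitely many times, always around an integer. By Corollary \ref{ratio}, we may assume for each $C$ that either it carries no regular point, or no fibre lies in $\J$ or in $\J'$.

Apply Lemma \ref{flat} and compactness. After shrinking $U$, the regular points lie in finitely many products $\mathbb D\times U$, where $\mathbb D$ is a closed disc whose Gauss point is nonresonant in every fibre. At that Gauss point, $W$ is analytic in $\kappa$.

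If it vanishes identically, then $W=0$ on every fibre, by connectedness. Then $\q'/\q$ is a function $\alpha(\kappa)$. On a fibre with a regular point, neither $\q$ nor $\q'$ vanishes identically, since $\Delta$ and $\Delta'$ are unbounded. By Corollary \ref{ratio}, the regular points of weight $k$ in $\mathbb D\times U$ form one set of type (iii).

Otherwise we shrink $U$ so that $W\ne0$ on every fibre, and so that Lemmas \ref{flat} and \ref{wron} hold uniformly. The next proposition then completes the proof.

\begin{prop}
In this case, $\mathbb D\times\{k\}$ has $O(k\exp(-\sqrt{\log k}))$ regular points.
\end{prop}
\begin{proof}
Apply Lemma \ref{model}(a) to a Frobenius eigenvector in $D_{\rm cris}$. In every model, a regular point then has a \emph{label} $j\in\frac12\Z$, defined up to sign, with
\[ g\approx j^2,\qquad |j|_\infty\le O(k)+20Q. \]
It has a similar label $j'$ for the second connection.

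\emph{Step 1. For a suitable constant $A$, a disc of radius $k^{-A}$ contains $O((\log k)^2)$ regular points.}

We may assume that the disc contains one. By Lemma \ref{flat}, for large $A$ a slightly larger disc lies in a model of period $Q\ge k^2$, and also in its next refinement. Since $|2j|_\infty<qQ/2$, that refinement has $n=\pm2j$. So all regular points of the disc have label $0$ from then on, and all their later cells have $n=0$.

The successive functions $g$ therefore differ by $\approx0$. On each later cell, intersected with the disc, this is less than the supremum of $|g|$ on any component. By Rouch\'e's theorem, the number of zeros of $g$ does not increase. Each component containing a regular point contains a zero, and by Lemma \ref{flat} the components eventually separate the points. Now \eqref{zeros} gives the bound.

\emph{Step 2. Reduction to one analytic disc.}

Take $r_1=C\log\log k$. For large $C$, a disc of radius $\ell^{1-r_1}$ around a regular point lies in models of width $\asymp(\log k)^2$.

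The set $\J\cap\J'$ is covered by $\exp(O(r_1^3))$ discs of radius $\ell^{-r_1}$. To see this, pass from radius $\ell^{-r}$ to radius $\ell^{-r-1}$. By \eqref{zeros}, each smaller disc that meets this set contains a zero of $g-\beta^2$, where $\beta$ runs over representatives of $\Z_\ell/\ell^{O(r^2)}$. Each of these functions has $O(r^2)$ zeros.

So it suffices to treat one disc of radius $\ell^{-r_1}$. On it, a point with label $j$ lies within $k^{-A}$ of one of the $O(r_1^2)$ zeros of $g-j^2$. By Step 1, each label occurs at most $(\log k)^{O(1)}$ times.

\emph{Step 3. Removal of the degenerate points.}

Define $\widetilde W$ like $W$, using $\sqrt g,\sqrt{g'}$ in place of $a,a'$. The function $\Phi=(gg')^3\,\partial g\cdot\widetilde W$ is analytic. By Lemmas \ref{flat} and \ref{wron}, its valuation at the Gauss point is $O(r_1^2)$. So it has $O(r_1^2)$ zeros.

Remove the discs of radius $\varrho=\exp(-(\log k)^{2/3})$ around these zeros. On each of them, $g$ varies by at most $\varrho^{1/2}$, so only $O(k\varrho^{1/4})$ labels occur. By Step 2, the number of removed points is within the stated bound.

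At the remaining points, $|g|$, $|g'|$, $|\partial g|$ and $|\widetilde W|$ are all at least $k^{-o(1)}$. Near each of them, $\sqrt g$ and $\sqrt{g'}$ are analytic on a disc of radius $k^{-o(1)}$.

\emph{Step 4. The determinant argument of Jarn\'ik and Bombieri--Pila} \cite{BoP}.

Fix the class of $j$ modulo a power of $\ell$ of size $\asymp k^{9/10}$. By Hensel's lemma and \eqref{zeros}, the remaining points in this class lie in $O(r_1^2)$ discs of radius $k^{-9/10+o(1)}$.

Suppose that one such disc contains three regular points at mutual distances at least $k^{-A}$. Form the determinant with rows $(1,\sqrt g,\sqrt{g'})$ at these points. By Taylor expansion, it is their Vandermonde determinant times a factor of absolute value $k^{o(1)}$, because $|\widetilde W|\ge k^{-o(1)}$. So its absolute value lies between $k^{-3A-1}$ and $k^{-2.6}$.

Choose the signs of the labels to match the square roots. The determinant with rows $(1,2j,2j')$ then has the same $\ell$-adic absolute value. It is thus a nonzero integer of size $O(k^2)$, divisible by a power of $\ell$ that is at least $k^{2.6}$. This is impossible.

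By Step 1, there are at most $k^{9/10+o(1)}$ remaining points.
\end{proof}

\section{THE SELF-DUALITY CONJECTURE}

We now prove Theorem \ref{main}. There are finitely many residual representations at the given tame level, and $\X^\iota$ has finitely many connected components. Fix one of each, with $\bar\rho$ absolutely irreducible. Let $\Y$ be the normalization of the union of the corresponding arithmetic components that are not essentially self-dual. Suppose that $\Y$ has infinite degree.

Let $\mathcal R$ be the global deformation ring of $\bar\rho$. Consider the split primes $\ell\ge5$ that are prime to the level and to $p(p-1)$. For each of them, $\tau_\fl$ and $L_\fl$ are elements of $\mathcal R$. Define $f_\ell\in\mathcal R\widehat\otimes\mathcal R$ by
\[ f_\ell(\pi_1,\pi_2)=(\tau_\fl(\pi_1)-4)(\tau_{\bar\fl}(\pi_1)-4)\big(L_\fl(\pi_1)L_{\bar\fl}(\pi_2)-L_{\bar\fl}(\pi_1)L_\fl(\pi_2)\big). \]
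This ring is noetherian. So the ideal generated by all the $f_\ell$ is generated by finitely many of them, say those for $\ell_1,\dots,\ell_r$.

Let $\mathcal P$ be the class of admissible weights satisfying the congruences of Theorem \ref{up} for $\ell_1,\dots,\ell_r$. Apply Theorem \ref{low} and Lemma \ref{etale}. For arbitrarily large $k\in\mathcal P$, we get $k/(\log k)^{O(1)}$ distinct forms of weight $k$ on $\Y$. None of them is a twist of its conjugate.

Remove the dihedral forms and the $r$ sets of type (i). The rest is unbounded in number. It is covered by boundedly many intersections of sets of types (ii) and (iii). So one intersection contains two forms $\pi_1,\pi_2$ that are not twists of each other. Then $f_\ell(\pi_1,\pi_2)=0$ for $\ell=\ell_1,\dots,\ell_r$, and hence for every $\ell$ under consideration.

Let $A_j=\ad^0\rho_{\pi_j}$. Its image is Zariski dense in $SO_3$, since $\rho_{\pi_j}$ is irreducible, not dihedral, and has distinct Hodge--Tate weights. Consider the Zariski closure of the image of $(A_1,A_1^\iota,A_2,A_2^\iota,\chi)$. Its identity component is $\mathbf H\times\mathbb G_m$, with $\mathbf H$ semisimple.

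On this group put $\tau_j=1+\tr A_j$, and define $\tau_j^\iota$ similarly. By Chebotarev, the relation $f_\ell=0$ holds identically there, with $\ell$ replaced by the coordinate $x$ of $\mathbb G_m$. Its first two factors are not identically zero. So
\[ x(x+1)^2(\tau_1+\tau_2^\iota-\tau_1^\iota-\tau_2)=x^2(\tau_1\tau_2^\iota-\tau_1^\iota\tau_2). \]
The coefficient of $x^3$ shows that $A_1\oplus A_2^\iota\cong A_1^\iota\oplus A_2$ on an open subgroup of the Galois group. There $A_1$ is isomorphic to $A_1^\iota$ or to $A_2$.

By Schur's lemma, the two representations then differ by a character of the whole Galois group. This character is trivial, because both take values in $SO_3$. So $\pi_1$ is a twist of $\pi_1^\iota$ or of $\pi_2$. Both cases were excluded, and Theorem \ref{main} follows. \qed

\medskip
\noindent\textbf{Remark.} A component of finite degree contributes only boundedly many forms to each weight. These fit inside the set (i) of Theorem \ref{up}, which is why the argument does not reach Hida families.

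\end{document}
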